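\documentclass[twoside]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\numberwithin{equation}{subsection}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{question}[proposition]{Open Question}
\newtheorem*{main-theorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\jet}{\mathbf j}

\begin{document}

\title[Collapsing vortices]{Collapsing Vortices and Blow-up for Defocusing Nonlinear Schr\"odinger Equations in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that smooth, compactly supported initial data can lead to blow-up in finite time for the defocusing nonlinear Schr\"odinger equation on $\RR^3$ with an energy supercritical power $p$. We do this for scalar radial solutions, for an exponent $p$ between $24$ and $61$, and for spherical vortices of high degree, for every sufficiently large $p$. The solutions are asymptotically self-similar, and are modeled on the collapse of a spherical cavity in a compressible fluid.
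\end{abstract}

\maketitle

\section{Introduction}

The defocusing nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
iv_t+\Delta v-|v|^{p-1}v=0,\qquad x\in\RR^3,
\end{equation}
conserves the mass $\|v\|_{L^2}^2$ and the positive energy
\begin{equation}
E(v)=\frac12\|\nabla v\|_{L^2}^2+\frac1{p+1}\|v\|_{L^{p+1}}^{p+1}.
\end{equation}
Here $v$ takes values in a finite dimensional complex inner product space $V$. For scalar $v$, finite energy solutions are global if $p<5$, by \cite{GV}, and if $p=5$, by \cite{CKSTT}. For $p>5$ the conserved quantities are supercritical, and it is a long-standing question whether regular, localized data can develop a singularity. See \cite{Bo}.

Blow-up is known in higher dimensions $n$. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} obtained it for $(n,p)=(5,9)$, $(6,5)$, $(8,3)$, $(9,3)$, from smooth imploding solutions of the compressible Euler equations. Their profiles dominate the dispersion only if $n\geq5$. Nonradial examples are given in \cite{CGSS}, and stable self-similar blow-up on the twelve-dimensional torus, for a large odd power, is obtained in \cite{OAI}. For the wave equation, \cite{SWZ} reaches $n=4$. In dimension three, Tao \cite{Tao} produced blow-up for Schr\"odinger systems whose nonlinearity is built to fit the solution. To our knowledge, no blow-up has been known for \eqref{nls} itself, for any $p$ or $V$.

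We look for singularities among the spherical vortices of Marzuola and Taylor \cite{MT}. Given an integer $\ell\geq0$, let $\pi$ be the representation of $SO(3)$ on spherical harmonics of degree $\ell$, and $V=\CC^{2\ell+1}$. Let $\Theta:\mathbb S^2\to V$ have as components an orthonormal basis of these harmonics, multiplied by the constant that makes $|\Theta|\equiv1$. The space $H^1_\pi(\RR^3)$ of \cite{MT} then consists of the functions in $H^1$ of the form
\begin{equation}\label{vortex}
v(x)=\psi(|x|)\,\Theta(x/|x|).
\end{equation}
This form is preserved by \eqref{nls}. For $\ell=0$ we get scalar radial functions. In \cite{MT} the nonlinearity is focusing, and the solutions are stationary up to a phase. We consider solutions of \eqref{nls} that are stationary up to a phase and a dilation:
\begin{equation}\label{ss}
v(t,x)=(1-t)^{-a+i\lambda}\,U\Bigl(\frac{x}{\sqrt{1-t}}\Bigr),\qquad a=\frac1{p-1}.
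\end{equation}

\begin{main-theorem}
There exist $p_1\in(24,61)$, $p_0<\infty$, and numbers $\ell_0(p)$ for $p\geq p_0$, with the following property. Assume that either
\begin{enumerate}
\item[(a)] $\ell=0$ and $p=p_1$, or
\item[(b)] $p\geq p_0$ and $\ell\geq\ell_0(p)$.
\end{enumerate}
Then \eqref{nls} has a solution \eqref{ss}, with $\lambda<0$ and $U$ nonzero, bounded and continuous. Moreover, there exists $v_0\in C_0^\infty(\RR^3,V)\cap H^1_\pi(\RR^3)$ such that the solution of \eqref{nls} with $v(0)=v_0$ belongs to $C([0,1),H^k)$ for each integer $0\leq k<p$ (for all $k$ if $p$ is an odd integer), and
\begin{equation}\label{conv}
(1-t)^{a-i\lambda}\,v\bigl(t,\sqrt{1-t}\,y\bigr)\longrightarrow U(y)\quad\text{as }t\nearrow1,
\end{equation}
uniformly in $y$. In particular, $\|v(t)\|_{L^\infty}\to\infty$ as $t\nearrow1$.
\end{main-theorem}

Case (a) gives blow-up for the scalar equation in dimension three. Case (b) includes all large odd integers $p$, for which \eqref{nls} is a $U(2\ell+1)$-invariant system with polynomial nonlinearity.

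The profile $U$ comes from a semiclassical limit, in which \eqref{nls} turns into the Euler equations of a gas. In place of an implosion with positive density at the center, we use the collapse of an empty cavity, a flow introduced by Hunter \cite{Hu} and computed extensively in \cite{La}. A cavity in a nearly incompressible fluid has radius close to $(1-t)^{2/5}$, in the sense of exponents. Compressibility raises the exponent, and so does the centrifugal force in a vortex. Either effect can be tuned so as to give the exponent $1/2$ required by \eqref{ss}. This is why $p$ is adjusted in case (a), while it can be prescribed in case (b). We do not use any result of \cite{Hu,La}, nor any numerical computation.

Section \ref{sec2} derives the ODE for $U$. In Section \ref{sec21} we drop the dispersion and find a solution that passes smoothly from subsonic to supersonic speed. In Section \ref{sec22} we follow it toward the cavity. Section \ref{sec3} restores the dispersion, in three steps: near infinity in Section \ref{sec31}, across the sonic point in Section \ref{sec32}, and down to the origin in Section \ref{sec33}. The last step is topological, and avoids any analysis of the boundary layer at the wall of the cavity. In Section \ref{sec4} we pass from $U$ to compactly supported data. An appendix holds the elementary computations used in Section \ref{sec2}.

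\begin{remark*}
The exponent $p_1$ is found by a continuity argument, and we do not claim that it is an integer. The data $v_0$ are taken on a manifold of finite codimension, and we make no claim of stability.
\end{remark*}

\section{Self-Similar Vortices}\label{sec2}

If $U(y)=\phi(r)\Theta(y/r)$, $r=|y|$, then \eqref{ss} solves \eqref{nls} away from $x=0$ provided
\begin{equation}\label{prof}
\phi''+\Bigl(\frac2r+\frac{ir}2\Bigr)\phi'+\Bigl(\lambda+ia-\frac{\ell(\ell+1)}{r^2}\Bigr)\phi=|\phi|^{p-1}\phi .
\end{equation}
We bring in a parameter $\ep>0$, and set
\begin{equation}\label{param}
s=\sqrt\ep\,r,\qquad b=16\ep^2\ell(\ell+1),\qquad \lambda=\frac{b-1}{16\ep},\qquad\gamma=\frac34-a .
\end{equation}
Throughout, $0<a<1/4$ and $0\leq b<1$. Write
\begin{equation}\label{madelung}
\phi=\ep^{-a}R(s)\exp\Bigl(\frac i\ep\int_1^s\Bigl(K(s')-\frac{s'}4\Bigr)ds'\Bigr),
\end{equation}
with $R>0$ and $K$ real. Then \eqref{prof} becomes
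\begin{equation}\label{sys}
\ep^2\Bigl(R''+\frac2sR'\Bigr)=(K^2+P-Q)R,\qquad (s^2R^2K)'=\gamma s^2R^2,
\end{equation}
where
\begin{equation}
P=R^{1/a},\qquad Q(s)=\frac{(s^2-1)(s^2+b)}{16s^2}.
\end{equation}
Note that $Q$ is increasing, $Q(1)=0$, and $Q'\geq1/8$ for $s\geq1$. The cavity will be the region $s<1$.

We seek a solution of \eqref{sys} on $(0,\infty)$, with $R$ bounded near $0$, such that, as $s\to\infty$,
\begin{equation}\label{out}
\pa_s^jR=O(s^{-2a-j}),\ \ j\leq2,\qquad \pa_s^j\Bigl(K-\frac s4\Bigr)=O(s^{-1-j}),\ \ j\leq1 .
\end{equation}
We call such a solution a \emph{profile}.

It is convenient to use the flux $M=s^2R^2K$ as the unknown. A function $M$ with $M'>0$ determines
\begin{equation}\label{derived}
\rho=s^2R^2=\frac{M'}\gamma,\qquad K=\frac M\rho,\qquad P=\Bigl(\frac\rho{s^2}\Bigr)^{1/2a},\qquad D=\frac Pa-4K^2,
\end{equation}
and \eqref{sys} is equivalent to the third order equation
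\begin{equation}\label{third}
\cN_\ep(M):=\ep^2\frac{(\sqrt\rho)''}{\sqrt\rho}-K^2-P+Q=0 .
\end{equation}
The flow is \emph{subsonic} where $D>0$, and \emph{supersonic} where $D<0$. For now we treat $a,b,\ep$ as independent, and impose \eqref{param} only in Section \ref{sec4}.

\subsection{The equation without dispersion}\label{sec21}

Take $\ep=0$ and $s>1$, so $K^2+P=Q$. Set
\begin{equation}
\zeta=\frac K{\sqrt Q},\qquad \zeta_*=(1+4a)^{-1/2},\qquad W=s^2Q^{2a+1/2},\qquad h=\frac{\sqrt Q}\gamma\,\frac{W'}W .
\end{equation}
Then
\begin{equation}\label{Mzeta}
M=W\zeta(1-\zeta^2)^{2a},\qquad D=\frac Qa\Bigl(1-\frac{\zeta^2}{\zeta_*^2}\Bigr),
\end{equation}
and $M'=\gamma\rho$ reads
\begin{equation}\label{zeta}
\Bigl(1-\frac{\zeta^2}{\zeta_*^2}\Bigr)\zeta'=\frac{\gamma(1-\zeta^2)}{\sqrt Q}\,(1-h\zeta).
\end{equation}
Combining $P'=Q'-2KK'$ with $K'=\gamma-2K/s-2aKP'/P$, we also get
\begin{equation}\label{Pprime}
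aD\,\frac{P'}P=Q'-2\gamma K+\frac{4K^2}s .
\end{equation}

By Lemma \ref{lemh}, $h$ decreases from $+\infty$ to a unique minimum and then increases to a limit larger than $1/\zeta_*$, with no other critical point. We say $(a,b)$ is \emph{transonic} if $\min h<1/\zeta_*$. In that case $h\zeta_*=1$ has exactly two roots $s_-<s_*$, and $h'(s_-)<0<h'(s_*)$.

\begin{lemma}\label{lemsep}
If $(a,b)$ is transonic, $\cN_0(M)=0$ has a smooth solution $M_0$ on a neighborhood of $[s_*,\infty)$, depending smoothly on $(a,b)$, with the following properties.
\begin{enumerate}
\item $\zeta(s_*)=\zeta_*$, $D(s_*)=0$, $D'(s_*)<0$, and $D<0$ on $(s_*,\infty)$.
\item The number $\beta=-4\gamma K(s_*)/D'(s_*)$ lies in $(0,1)$.
\item $M_0=s^{4\gamma}e^{\theta(\tau)}$, where $\tau=s^{-2}$ and $\theta$ is smooth up to $\tau=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the planar vector field whose $s$-component is $1-\zeta^2/\zeta_*^2$ and whose $\zeta$-component is the right side of \eqref{zeta}. It vanishes at $(s_*,\zeta_*)$. With $c=\gamma(1-\zeta_*^2)/\sqrt{Q(s_*)}$, its linearization there has determinant $-2ch'(s_*)<0$, so this point is a saddle. The slopes $m$ of the two separatrices solve
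\[
2m^2-cm=c\,\zeta_*^2h'(s_*).
\]
We take the separatrix with $m>0$, so $2m>c$. By \eqref{Mzeta}, $D'(s_*)=-2mQ/(a\zeta_*)<0$. Since $1-\zeta_*^2=4a\zeta_*^2$, we get $\beta=c/2m\in(0,1)$.

For $s>s_*$ we have $h\zeta_*>1$, so \eqref{zeta} shows that $\zeta$ keeps increasing. The quantity $\zeta'/(1-\zeta^2)$ is locally bounded, and is at least a constant times $1/s$ for large $s$. Hence $\zeta_*<\zeta<1$ on $(s_*,\infty)$ and $\zeta\to1$. Thus $\tau P\to0$ and $K/s\to1/4$.

By \eqref{Pprime} and $K^2=Q-P$, the quantity $sP'/P$ is a smooth function of $(\tau,\tau P)$ near $(0,0)$, with value $-2$ there. It follows first that $\tau P=O(s^{-3})$, and then that $s^2P$ has a positive limit and solves a nonsingular ODE in $\tau$, up to $\tau=0$. As $M_0=s^{4\gamma}(s^2P)^{2a}(K/s)$, we have (3).
\end{proof}

\subsection{Approach to the cavity}\label{sec22}

We now continue $M_0$ to the left of $s_*$. At first its graph lies in
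\[
\Omega=\{(s,\zeta):1<s<s_*,\ 0<\zeta<1/h(s)\},
\]
with $\zeta<\zeta_*$. As long as it stays in $\Omega$, \eqref{zeta} gives $\zeta'>0$, so the flow remains subsonic. We say that $(a,b)$ is of \emph{type I} if the graph leaves $\Omega$ through $\zeta=0$ at some $s>1$, and of \emph{type II} if it leaves through $h\zeta=1$ at some $s>1$.

Both kinds of exit are transversal. In the first case $\zeta'>0$. In the second case $h>1/\zeta_*$, so $s<s_-$, and $(h\zeta)'=h'\zeta<0$.

An \emph{admissible path} is a continuous path $\sigma\mapsto(a,b)$, $0\leq\sigma\leq1$, of transonic pairs, which starts at a pair of type I and ends at a pair of type II. The following is proved in Appendix \ref{appB}.

\begin{lemma}\label{lempaths}
\emph{(a)} There is an admissible path with $b=0$ and $1/60\leq a<(3-2\sqrt2)/4$.

\emph{(b)} For each sufficiently small $a>0$, there is an admissible path along which $a$ is constant and $b>0$.
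\end{lemma}

Here is the consequence that we need.

\begin{proposition}\label{propwindow}
Given an admissible path, there exist $s_0>1$ and $0<\sigma_1<\sigma_2<1$ such that the following holds for $\sigma\in[\sigma_1,\sigma_2]$. The solution $M_0$ extends to a neighborhood of $[s_0,\infty)$, with $D>0$ on $[s_0,s_*)$, and
\begin{equation}\label{s0}
Q(s_0)<\frac1{200},\qquad K(s_0)\geq0,\qquad P'(s_0)>0 .
\end{equation}
Furthermore,
\begin{equation}\label{ends}
K(s_0)=0\ \text{ for }\sigma=\sigma_1,\qquad K(s_0)>\gamma(s_0-1)\ \text{ for }\sigma=\sigma_2 .
\end{equation}
\end{proposition}

\begin{proof}
Choose $s_0$ smaller than the exit points for $\sigma=0,1$, and so close to $1$ that, for all $\sigma$, we have $s_0<s_-$, $Q(s_0)<1/200$, and
\begin{equation}\label{null}
\frac{\sqrt{Q(s_0)}}{h(s_0)}>\gamma(s_0-1).
\end{equation}
This is possible because the left side of \eqref{null} is asymptotic to $2\gamma(s_0-1)/(1+4a)$.

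Follow the graph of $\zeta$ to the left until it leaves $\Omega\cap\{s>s_0\}$. The exit point lies on an arc made of three consecutive pieces, given by $\zeta=0$, by $s=s_0$, and by $h\zeta=1$. By transversality it is continuous in $\sigma$. It starts on the first piece and ends on the third. Hence, on some interval $[\sigma_1,\sigma_2]$, it stays on the middle piece and passes from $\zeta=0$ to $\zeta=1/h(s_0)$. With \eqref{null}, this gives \eqref{ends}. Finally, $2\gamma K(s_0)\leq2\gamma\sqrt{Q(s_0)}<1/8$, so \eqref{Pprime} gives $P'(s_0)>0$.
\end{proof}

\section{Profiles with Dispersion}\label{sec3}

Fix an admissible path, with $s_0,\sigma_1,\sigma_2$ as in Proposition \ref{propwindow}. In this section $\sigma\in[\sigma_1,\sigma_2]$, $\ep$ is small, and all estimates are uniform in $\sigma$. Choose $d>0$ such that $s_*-d>s_0$ and, for the solution $M_0$,
\begin{equation}\label{Dneg}
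D'<0\quad\text{on }[s_*-d,s_1],\qquad s_1=s_*+d .
\end{equation}

We will perturb approximate solutions $\bar M$ of \eqref{third}, and we put bars on the quantities \eqref{derived} attached to $\bar M$. If
\begin{equation}\label{dev}
R=\bar Re^\delta,\qquad\eta=\ep\delta',\qquad M=\bar M+\bar\rho\,\nu,
\end{equation}
then \eqref{sys} takes the form
\begin{equation}\label{pert}
\begin{aligned}
\ep\delta'&=\eta,\\
\ep\eta'&=(\bar K+\nu)^2e^{-4\delta}-\bar K^2+\bar P(e^{\delta/a}-1)-\eta^2-\ep\frac{\bar\rho'}{\bar\rho}\eta-\cN_\ep(\bar M),\\
\nu'&=\gamma(e^{2\delta}-1)-\frac{\bar\rho'}{\bar\rho}\nu .
\end{aligned}
\end{equation}
The linear part of the second equation is $\ep\eta'=\bar D\delta+2\bar K\nu-\ep(\bar\rho'/\bar\rho)\eta$. We write $\jet f=(f,f',f'')(s_1)$.

\subsection{Solutions near infinity}\label{sec31}

We first work on $s\geq s_*+d/2$. Put $M=s^{4\gamma}e^{\theta(\tau)}$, and let a dot denote $\tau\pa_\tau$. Then
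\[
K=s\,(4-2\dot\theta/\gamma)^{-1},\qquad P=\tau\,e^{\theta/2a}(4-2\dot\theta/\gamma)^{1/2a}.
\]
After multiplication by $\tau$, equation \eqref{third} becomes
\begin{equation}\label{Feq}
\cF(\tau,\theta,\dot\theta)=\ep^2\tau^2\,\mathcal B(\dot\theta,\ddot\theta,\dddot\theta),
\end{equation}
where $\cF=\tau(K^2+P-Q)$ and $\mathcal B=s^2(\sqrt\rho)''/\sqrt\rho$ are smooth in their arguments. We have $\cF(0,\theta,0)=0$ and $\pa_\theta\cF=O(\tau^2)$. Along $M_0$, the derivative $\pa\cF/\pa\dot\theta$ is a nonvanishing multiple of $\tau D$, and so is bounded away from zero.

Thus, near $M_0$, the equation $\cF=0$ is a nonsingular first order ODE in $\tau\geq0$. Let $\theta_0(\tau;A)$ be its solution with $\theta_0(0)=A$, for $A$ near the value $A_0$ that gives $M_0$. Given a large integer $J$, substitute
\[
\theta=\sum_{0\leq j<J}\ep^{2j}\theta_j(\tau;A)
\]
into \eqref{Feq}. For $j\geq1$ we obtain an equation
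\[
(\pa_{\dot\theta}\cF)\,\tau\pa_\tau\theta_j+(\pa_\theta\cF)\,\theta_j=g_j,
\]
where $g_j$ is smooth and is determined by the earlier terms. By induction, $g_j=O(\tau^{2j})$, and there is a unique smooth solution with $\theta_j(0)=0$, which is $O(\tau^{2j})$. The resulting function $M_A$ is smooth in $(s,A,\ep^2,a,b)$, satisfies \eqref{out}, and has
\begin{equation}\label{resid}
\cN_\ep(M_A)=O(\ep^{2J}s^{2-4J}).
\end{equation}
The same bound holds for the derivatives of $\cN_\ep(M_A)$ in $s$ and $A$.

\begin{lemma}\label{lemfar}
Given $N$, take $J$ large enough. Then, for small $\ep$ and $A$ near $A_0$, \eqref{third} has a solution $M_A^+$ on $[s_1,\infty)$ satisfying \eqref{out}. The vector $\jet M_A^+$ is continuous in $(\sigma,\ep,A)$ and $C^1$ in $A$, and
\begin{equation}\label{jetfar}
|\jet M_A^+-\jet M_A|+|\pa_A(\jet M_A^+-\jet M_A)|\leq\ep^N .
\end{equation}
\end{lemma}

\begin{proof}
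Use \eqref{pert} with $\bar M=M_A$. On $[s_1,\infty)$, $-\bar D$ is comparable to $s^2$, and
\[
\bar D'=O(s),\qquad\bar K=O(s),\qquad\bar K'=O(1),\qquad\bar\rho'/\bar\rho=O(1/s).
\]
For a solution $w=(\delta,\eta,\nu)$ of the homogeneous linear part of \eqref{pert}, set
\[
\tilde\delta=\delta+2\bar K\nu/\bar D,\qquad\mathcal E=-\bar D\tilde\delta^2+\eta^2+\nu^2 .
\]
In $\mathcal E'$ the two terms of size $1/\ep$ cancel, leaving $|\mathcal E'|\leq C\mathcal E/s$. So the propagator $\Psi(s,s')$ of the linear system satisfies $|\Psi(s,s')|\leq C(s')^C$ for $s_1\leq s\leq s'$, with $C$ independent of $\ep$ and $J$.

The remaining terms in the equation for $w'$ are a part $G_1(s,w)=O(\ep^{-1}s^2|w|^2)$, smooth and vanishing to second order at $w=0$, and the residual $G_2=O(\ep^{2J-1}s^{2-4J})$. If $N'$ is large, and $J$ is large depending on $N'$, the map
\[
w\longmapsto-\int_s^\infty\Psi(s,s')\bigl(G_1(s',w(s'))+G_2(s')\bigr)\,ds'
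\]
is a contraction of the set $\{|w(s)|\leq\ep^{N'}s^{-N'}\}$. Its fixed point is continuous in the parameters.

The $A$-derivative of $w$ solves a linear integral equation of the same kind, with the additional source $O(\ep^{-1}s^2|w|)$. It therefore obeys the same bound, up to the loss of a fixed power of $s/\ep$. Taking $N'$ large gives \eqref{jetfar}. Also \eqref{out} follows, since \eqref{pert} shows that $w'$ decays rapidly as well.
\end{proof}

\subsection{Passage through the sonic point}\label{sec32}

On a neighborhood of $[s_0,s_1]$ we look for
\[
\bar M=M_0+\sum_{1\leq j<J}\ep^{2j}M^{(j)},\qquad\cN_\ep(\bar M)=O(\ep^{2J})\ \text{ in }C^\infty .
\]
Each $M^{(j)}$ must solve an equation
\begin{equation}\label{fuchs}
Df'+4\gamma Kf=g,
\end{equation}
with $D,K$ those of $M_0$, and with $g$ smooth and already known. The only singular point is $s_*$, and nonzero solutions of the homogeneous equation behave there like $|s-s_*|^\beta$. Since $0<\beta<1$, \eqref{fuchs} has a unique smooth solution, depending smoothly on the parameters. (Solve for a Taylor polynomial at $s_*$, and integrate the remainder from $s_*$.) This defines $\bar M$.

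Since $\pa_AM_A(s_1)\neq0$, we can choose $A_\ep$, smooth in $\ep^2$, such that $M_{A_\ep}(s_1)=\bar M(s_1)$. Near $s_1$, the Taylor coefficients of these two functions in $\ep^2$ solve the same nonsingular first order equations, with the same values at $s_1$. Hence
\begin{equation}\label{match}
M_{A_\ep}-\bar M=O(\ep^{2J})\quad\text{in $C^\infty$, near }s_1 .
\end{equation}

The linearization of $\cN_\ep$ at $\bar M$, multiplied by $2\gamma\bar\rho$, is
\begin{equation}
\cL f=\ep^2(f'''+c_2f''+c_1f')-\bar Df'-4\gamma\bar Kf,
\end{equation}
with $c_1,c_2$ bounded in $C^\infty$. Let $f_0$ be the value of $\pa_AM_A$ at $A=A_\ep$. By \eqref{resid} and \eqref{match}, $\cL f_0=O(\ep^{2J})$ in $C^\infty$ near $s_1$. Also $f_0(s_1)$ is bounded away from zero. We consider the following problem for a function $f$ on $[s_0,s_1]$ and a real number $\alpha$:
\begin{equation}\label{bvp}
\cL f=g,\qquad f'(s_0)=e,\qquad\jet f=\alpha\,\jet f_0+z .
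\end{equation}
Here $g$, $e\in\RR$ and $z\in\RR^3$ are given. The gain of positivity from repeated differentiation at a sonic point, used in the next proof, also plays a central role in \cite{MRRS}.

\begin{lemma}\label{lemlin}
There are integers $k,m$, independent of $J$, such that for large $J$ and small $\ep$ the problem \eqref{bvp} has a unique solution, and
\begin{equation}\label{linest}
\|f\|_{C^{k+5}}+|\alpha|\leq\ep^{-m}\bigl(|e|+|z|+\|g\|_{C^{k+2}}\bigr).
\end{equation}
If $e=1$, $z=0$ and $g=0$, then, as $\ep\to0$,
\begin{equation}\label{layer}
f(s_0)\to0,\qquad\ep f''(s_0)\to-\sqrt{D(s_0)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal I=[s_*-d,s_1]$. Choose $B$ such that $\frac32B-c_2\geq1$ on $\mathcal I$. Then, using \eqref{Dneg}, choose $k\geq3$ such that
\begin{equation}\label{kchoice}
\Bigl(\frac12-k\Bigr)\bar D'+\frac B2\bar D-4\gamma\bar K\geq1\quad\text{on }\mathcal I .
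\end{equation}
Take $J>k$. Consider a sequence of solutions of \eqref{bvp}, with $\ep\to0$, $\sigma$ convergent, and
\[
\|f\|_{C^1}\leq1,\qquad|z|+\|g\|_{C^{k+2}}\leq\ep^{2k+1}.
\]
We claim that
\begin{equation}\label{claim}
\sup|f|\to0,\qquad\sup|f'|\leq|e|+o(1).
\end{equation}

First, any limit point of the sequence in $C^0$ is a Lipschitz solution of \eqref{fuchs} with $g=0$. Since $0<\beta<1$, it vanishes. So $\sup|f|\to0$, and $\alpha\to0$.

Next we bound the derivatives of $f$, up to order $k+2$, at the two ends of $\mathcal I$. At $s_1$, the function $\tilde f=f-\alpha f_0$ has $\jet\tilde f=O(\ep^{2k+1})$, and $\cL\tilde f$ and its first $k$ derivatives are $O(\ep^{2k+1})$. Solving for the highest derivative gives $\tilde f^{(j+2)}(s_1)=O(\ep^{2k+1-2j})$ for $j\leq k$, as required. Near $s_*-d$, the function $w=f'$ solves
\begin{equation}\label{well}
\ep^2(w''+c_2w'+c_1w)-\bar Dw=4\gamma\bar Kf+g,
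\end{equation}
and $\bar D$ has a positive lower bound. Differentiate $j$ times, multiply by $\chi^2w^{(j)}$, with $\chi$ a cutoff, and integrate. By induction on $j\leq k+2$, both $w^{(j)}$ and $\ep w^{(j+1)}$ are bounded in $L^2$ near $s_*-d$. This gives the required bound there.

On $\mathcal I$, the function $u=f^{(k)}$ satisfies
\[
\ep^2(u'''+c_2u'')-\bar Du'-(k\bar D'+4\gamma\bar K)u
=O\Bigl(1+\ep^2|u'|+\ep^2|u|+\sum_{j<k}|f^{(j)}|\Bigr).
\]
Multiply by $e^{Bs}u$ and integrate by parts. The boundary terms are bounded. The coefficient of $e^{Bs}\ep^2(u')^2$ is $\frac32B-c_2$, and that of $e^{Bs}u^2$ is the left side of \eqref{kchoice}, plus $O(\ep^2)$. After absorbing the terms $O(\ep^2|u||u'|)$, we get
\[
\|f^{(k)}\|_{L^2(\mathcal I)}\leq C\bigl(1+\|f\|_{H^{k-1}(\mathcal I)}\bigr).
\]
By interpolation, $f$ is bounded in $H^k(\mathcal I)$. Hence $f'\to0$ uniformly on $\mathcal I$. On $[s_0,s_*-d]$, the maximum principle for \eqref{well} now gives $|w|\leq|e|+o(1)$. This proves \eqref{claim}.

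It follows from \eqref{claim} that, for small $\ep$, every solution of \eqref{bvp} satisfies
\[
\|f\|_{C^1}+|\alpha|\leq C|e|+C\ep^{-2k-1}\bigl(|z|+\|g\|_{C^{k+2}}\bigr).
\]
Otherwise we could normalize $\|f\|_{C^1}=1$ and have $e\to0$, which contradicts \eqref{claim}. The equation then bounds the higher derivatives, each at the cost of a fixed power of $\ep$, and we have \eqref{linest}. Since $f$ is determined by $\alpha$ through its Cauchy data at $s_1$, \eqref{bvp} is a single linear equation for $\alpha$. So uniqueness implies existence.

Finally, take $e=1$, $z=0$, $g=0$. Then $f$ is bounded in $C^1$ and tends to $0$ uniformly. By \eqref{well}, $f'(s_0+\ep\xi)$ converges in $C^1_{\rm loc}[0,\infty)$ to the bounded solution of $w_{\xi\xi}=D(s_0)w$ with $w(0)=1$. This gives \eqref{layer}.
\end{proof}

Now fix $N_1=3m+4$, $N=N_1+m+2$, and a correspondingly large $J\geq N$.

\begin{proposition}\label{propfamily}
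For small $\ep$ and $|e|\leq\ep^{N_1}$, \eqref{third} has a solution $M$ on $[s_0,\infty)$ satisfying \eqref{out}, whose Cauchy data at $s_0$ are continuous in $(\sigma,\ep,e)$. In the notation \eqref{dev}, $(\delta,\eta,\nu)(s_0)=O(\ep^{N_1})$. If $e=\pm\ep^{N_1}$, then at $s_0$, as $\ep\to0$,
\begin{equation}\label{conedata}
\frac\delta e\to\frac1{2\gamma\rho(s_0)},\qquad\frac\eta\delta\to-\sqrt{D(s_0)},\qquad\frac\nu\delta\to0 .
\end{equation}
\end{proposition}

\begin{proof}
On $[s_0,s_1]$ we look for $M=\bar M+f$, with
\[
f'(s_0)=e,\qquad\jet M=\jet M^+_{A_\ep+\alpha},
\]
and we extend it by $M^+_{A_\ep+\alpha}$. This is the problem \eqref{bvp}, where now $g$ depends on $f$ and $z$ depends on $\alpha$. By \eqref{jetfar} and \eqref{match}, on the ball $\|f\|_{C^{k+5}}+|\alpha|\leq\kappa$, with $\kappa$ small, we have
\[
|z|+\|g\|_{C^{k+2}}\leq C(\ep^N+\kappa^2),
\]
and the Lipschitz constant of $(z,g)$ is at most $C(\ep^N+\kappa)$.

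Take $\kappa=\ep^{N_1-m-1}$. By \eqref{linest} and the contraction principle, there is a unique solution in this ball, continuous in the parameters. It differs by $O(\ep^{N_1+2})$, in $C^{k+5}$, from $e$ times the solution in \eqref{layer}. Since $e^{2\delta}=1+f'/(\gamma\bar\rho)$ and $\nu=f/\bar\rho$, the remaining assertions follow.
\end{proof}

\subsection{Continuation to the origin}\label{sec33}

Let $\ep=\ep(\sigma)$ be a positive continuous function on $[\sigma_1,\sigma_2]$, with small supremum. Proposition \ref{propfamily} gives a family of solutions, parametrized by the closed rectangle
\[
\Sigma=\{(\sigma,e):\sigma_1\leq\sigma\leq\sigma_2,\ |e|\leq\ep(\sigma)^{N_1}\}.
\]
We continue them to the left of $s_0$. With $Y=\ep R'/R$, the system \eqref{sys} is
\begin{equation}\label{ricc}
\begin{aligned}
\ep Y'&=K^2+P-Q-Y^2-2\ep Y/s,\\
\ep K'&=\ep\gamma-2\ep K/s-2YK,\\
\ep P'&=PY/a .
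\end{aligned}
\end{equation}
Consider the region
\begin{equation}
\cD=\{(s,Y,K):\ Y>0,\ K>0,\ s^2(Y^2+K^2)<4\}.
\end{equation}
By \eqref{s0} and Proposition \ref{propfamily}, at $s=s_0$ we have $Y>0$, $P<1$ and $s^2(Y^2+K^2)<1$. Also $s_0^2<1.08$. As long as a solution is in $\cD$, the functions $R$ and $P$ decrease as $s$ decreases, so the solution can be continued. If it stays in $\cD$ on all of $(0,s_0]$, it is a profile.

Assume that this happens for no parameter in $\Sigma$. Then each solution has an \emph{exit point} $(s,Y,K)$, at the largest $s\in(0,s_0]$ for which it is not in $\cD$. If $K(s_0)\leq0$, the exit is at $s_0$.

\begin{lemma}\label{lemexit}
The exit point is a continuous function on $\Sigma$.
\end{lemma}

\begin{proof}
It suffices to check that, on meeting $\pa\cD$, the solution leaves $\overline{\cD}$ at once as $s$ decreases. Where $K=0$, this follows from $K'=\gamma$. Where $s^2(Y^2+K^2)=4$, \eqref{ricc} gives
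\[
\frac\ep2\bigl(s^2(Y^2+K^2)\bigr)'=Y\bigl(s^2(P-Q)-4\bigr)+\ep\Bigl(\gamma s^2K-\frac4s\Bigr)<0,
\]
because $P<1$, $-s^2Q\leq1/8$, $sK\leq2$ and $s^2<1.08$.

At an exit with $Y=0$ we have $s<s_0$, and $Y>0$ just to the right, so $Y'\geq0$. Suppose $Y'=0$. Then $K^2+P=Q$, hence $s>1$ and $K\leq\sqrt{Q(s_0)}$. By \eqref{s0},
\[
\ep Y''=2K(\gamma-2K/s)-Q'\leq2\gamma\sqrt{Q(s_0)}-\frac18<0 .
\]
This would make $Y$ negative to the right. So $Y'>0$.
\end{proof}

Let $K_c=\zeta_*\sqrt{Q(s_0)}$. We cover $\Sigma$ by three closed sets, according to the exit point:
\begin{align*}
\cA_1&:\quad K\leq0,\\
\cA_2&:\quad Y=0\ \text{ and }\ K\leq K_c,\\
\cA_3&:\quad s^2(Y^2+K^2)=4,\quad\text{or}\quad Y=0\ \text{ and }\ K\geq K_c .
\end{align*}
Clearly
\begin{equation}\label{empty}
\cA_1\cap\cA_2\cap\cA_3=\emptyset .
\end{equation}

\begin{lemma}\label{lemsides}
If $\sup\ep$ is small enough, the four sides of $\Sigma$ have the following properties.
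\begin{enumerate}
\item The side $\sigma=\sigma_1$ lies in $\cA_1$.
\item The side $\sigma=\sigma_2$ is disjoint from $\cA_1$.
\item The side $e=\ep^{N_1}$ lies in $\cA_1\cup\cA_2$.
\item The side $e=-\ep^{N_1}$ lies in $\cA_1\cup\cA_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Gronwall's inequality to \eqref{pert}. This gives $(\delta,\eta,\nu)=O(\ep^{N_1})$ on $[s_0-\ep,s_0]$, so $Y$ stays positive and small there. By \eqref{ends}, $\bar K(s_0)=O(\ep^2)$, and $\bar K'=\gamma+o(1)$ on this interval. Hence $K(s_0-\ep)<0$, and the exit is in $\cA_1$.

For (2), note that $K(s_0)>0$. Suppose the exit is at $s'<s_0$, with $K(s')=0$. Then $R$ is increasing on $[s',s_0]$, and
\begin{equation}\label{Kint}
K(s_0)=\frac\gamma{s_0^2R(s_0)^2}\int_{s'}^{s_0}s^2R^2\,ds .
\end{equation}
Fix a small $\kappa>0$. For $s\leq1-\kappa$ we have $-Q\geq\kappa/16$, so $\ep^2(s^2R')'\geq\kappa s^2R/16$. If $s'<1-\kappa$, we integrate this, using $R'(s')\geq0$ and $sY\leq2$, to get
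\[
\int_{s'}^{1-\kappa}s^2R\,ds\leq\frac{32\ep}\kappa R(s_0).
\]
In either case \eqref{Kint} gives $K(s_0)\leq\gamma(s_0-1+\kappa+32\ep/\kappa)$. This contradicts \eqref{ends} if $\kappa$, and then $\ep$, are small.

For (3) and (4), put
\[
\xi=(s_0-s)/\ep,\qquad\kappa=-\eta/\delta,\qquad\omega=\nu/\delta,\qquad D_0=D(s_0)>0 .
\]
As long as $\kappa,\omega$ are bounded, $\ep^{N_1+1}\leq|\delta|\leq1$ and $\ep\xi=o(1)$, \eqref{pert} gives
\[
\delta_\xi=\kappa\delta,\qquad
\kappa_\xi=D_0-\kappa^2+O(|\omega|+|\delta|)+o(1),\qquad
\omega_\xi=-\kappa\omega+O(\ep).
\]
Fix a small $\delta_0>0$. In view of \eqref{conedata}, we have $\frac12\sqrt{D_0}\leq\kappa\leq2\sqrt{D_0}$ and $\omega=o(1)$ until $|\delta|$ reaches $\delta_0$, which it does at some $\xi=O(\log(1/\ep))$. During this stage $s^2(Y^2+K^2)<4$, the function $\delta$ has the sign of $e$, and
\[
Y=\bar Y-\kappa\delta,\qquad0<\bar Y=\ep\bar R'/\bar R\leq C\ep .
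\]
If $e>0$, then $Y$ vanishes while $\delta$ is still $O(\ep)$. Up to that point $K=K(s_0)+o(1)<K_c$, since $M_0$ is subsonic at $s_0$. This proves (3).

If $e<0$, then $Y>0$ throughout this stage, so an exit during it belongs to $\cA_1$. To see what happens afterward, suppose (4) fails along a sequence with $\ep\to0$ and $\sigma$ convergent. Translate $\xi$ so that $\delta=-\delta_0$ at $\xi=0$. Along a subsequence, $R$ converges in $C^1_{\rm loc}$ to a solution of
\begin{equation}\label{fast}
R_{\xi\xi}=\Phi(R)R,\qquad\Phi(R)=\mu^2s_0^{-4}R^{-4}+R^{p-1}-Q(s_0),
\end{equation}
as long as that solution is positive. Here $\mu=M_0(s_0)\geq0$. Let $R_+$ be the value of $R$ at $s_0$ for the solution $M_0$. Then $\Phi(R_+)=0$ and $R_+\Phi'(R_+)=D_0>0$, and the limit solution has $R(0)<R_+$ and $R_\xi(0)<0$. Recall that $Y=-R_\xi/R$.

If $\mu=0$, then $\Phi<0$ on $(0,R_+)$. So $R$ reaches $0$ at a finite $\xi$, while $Y$ stays positive and tends to $\infty$. For small $\ep$, the true solution therefore leaves $\cD$ before $Y$ vanishes, and the exit is in $\cA_1\cup\cA_3$.

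If $\mu>0$, then $\Phi$ is strictly convex in $\log R$. It has one more zero $R_-<R_+$, and is negative exactly on $(R_-,R_+)$. At $R_-$ we have $R\Phi'=D<0$, which by \eqref{Mzeta} means $K>K_c$. The solution of \eqref{fast} decreases until it has a nondegenerate minimum at a value below $R_-$. There $Y$ changes sign, and $K=\mu/(s_0R)^2>K_c$. For small $\ep$, the true solution has $K>K_c$ at the first zero of $Y$, and again the exit is in $\cA_1\cup\cA_3$. This contradiction proves (4).
\end{proof}

We use the lemma of Knaster, Kuratowski and Mazurkiewicz \cite{KKM}. It says that if a triangle with vertices $z_1,z_2,z_3$ is covered by closed sets $\cA_1,\cA_2,\cA_3$, with $z_i\in\cA_i$ and each edge $z_iz_j$ contained in $\cA_i\cup\cA_j$, then the three sets have a common point. Regard $\Sigma$ as a topological triangle, with vertices
\[
z_1=(\sigma_1,0),\qquad z_2=(\sigma_2,\ep^{N_1}),\qquad z_3=(\sigma_2,-\ep^{N_1}).
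\]
Lemma \ref{lemsides} verifies the hypotheses, and we contradict \eqref{empty}. So some solution never leaves $\cD$. We have proved the following.

\begin{proposition}\label{propprofile}
Given an admissible path, there exists $\ep_0>0$ with this property. For each continuous function $\ep:[0,1]\to(0,\ep_0]$, there exists $\sigma\in(0,1)$ such that \eqref{sys}, with parameters $(a(\sigma),b(\sigma),\ep(\sigma))$, has a profile.
\end{proposition}

\section{Supercritical NLS with vortex initial data}\label{sec4}

We now prove the Main Theorem. We first obtain the exact solutions \eqref{ss}. They have infinite energy, and Section \ref{sec42} produces compactly supported data with the same singularity.

\subsection{Exact self-similar solutions}\label{sec41}

For case (a), apply Proposition \ref{propprofile} to the path in Lemma \ref{lempaths}(a), with $\ep$ a small constant. We get a profile with $b=0$, hence $\ell=0$, for an exponent
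\begin{equation}
p_1=1+1/a\in(13+8\sqrt2,\,61].
\end{equation}
Along the path, as constructed in Appendix \ref{appB}, $a$ is strictly increasing. Since $\sigma>0$, we have $p_1<61$.

For case (b), fix a large $p$ and use the path in Lemma \ref{lempaths}(b), with
\[
\ep(\sigma)=\frac{\sqrt{b(\sigma)}}{4\sqrt{\ell(\ell+1)}}.
\]
This is at most $\ep_0$ for all large $\ell$, and \eqref{param} holds.

In both cases, \eqref{madelung} gives a bounded function $U$, solving
\begin{equation}\label{Ueq}
\Delta U+\frac i2\,y\cdot\nabla U+(\lambda+ia)U=|U|^{p-1}U
\end{equation}
on $\RR^3\setminus\{0\}$. Cutting off a ball of radius $\kappa$ in the weak form of \eqref{Ueq} produces errors $O(\kappa)$. So \eqref{Ueq} holds in the sense of distributions on $\RR^3$, and elliptic regularity gives $U\in H^2_{\rm loc}$. By \eqref{out},
\begin{equation}\label{Usym}
|\nabla^jU(y)|\leq C|y|^{-2a-j},\qquad j\leq2,\ |y|\geq1 .
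\end{equation}

Fix $\varsigma$ with $s_c:=3/2-2a<\varsigma<3/2$. Let $X$ be the space of functions of the form \eqref{vortex} in $\dot H^\varsigma\cap\dot H^2$, normed by
\[
\|v\|_X^2=\int\bigl(|\xi|^{2\varsigma}+|\xi|^4\bigr)|\hat v(\xi)|^2\,d\xi .
\]
Elements of $X$ are continuous and vanish at infinity, $\|v\|_{L^\infty}\leq C\|v\|_X$, and $C_0^\infty\cap X$ is dense in $X$. By \eqref{Usym}, the part of $U$ where $|y|\approx2^j$ has norm $O(2^{j(s_c-\varsigma)})$. Hence $U\in X$, and \eqref{ss} is a solution of \eqref{nls} in $C([0,1),X)$.

\subsection{Compactly supported data}\label{sec42}

The argument here is a stable manifold construction for a renormalization map. For the use of spaces slightly above the critical regularity in such problems, see \cite{Li}, which treats the focusing profiles of \cite{BMR}.

Let $F(v)=|v|^{p-1}v$. By the product and composition estimates in $\dot H^\varsigma\cap L^\infty$ and $\dot H^2\cap L^\infty$ (see \cite{BCD}, Chapter 2), the space $\dot H^\varsigma\cap\dot H^2$ is an algebra, and $F:X\to X$ is $C^1$, with locally Lipschitz derivative. Also $e^{it\Delta}$ is unitary on $X$. So, for $v_0$ near $U$ in $X$, the solution $v$ of \eqref{nls} exists on $[0,3/4]$, and is a $C^1$ function of $v_0$. Set
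\begin{equation}
\cR v_0=S\,v(3/4),\qquad Sw(y)=4^{-a+i\lambda}\,w(y/2).
\end{equation}
Then $\cR U=U$, and $\|S\|\leq2^{s_c-\varsigma}<1$. We regard $X$ as a real Hilbert space.

\begin{lemma}\label{lemcompact}
The derivative $L=D\cR(U)$ differs from $Se^{3i\Delta/4}$ by a compact operator.
\end{lemma}

\begin{proof}
Let $v$ be the solution \eqref{ss}, and let $w_j$ solve the linearized equation
\[
i\pa_tw_j+\Delta w_j=DF(v)w_j,\qquad0\leq t\leq3/4,
\]
with $w_j(0)\to0$ weakly in $X$. By Duhamel's formula, it suffices to show that $DF(v)w_j\to0$ in $L^1_tX$.

The sequence $w_j$ is bounded in $C_tX$, and $w_j(t)\to0$ weakly for each $t$. So $w_j\to0$ in $L^2_tL^2_{\rm loc}$. The local smoothing estimate \cite{CS},
\[
\|\chi\,|\nabla|^{1/2}e^{it\Delta}g\|_{L^2_{t,x}}\leq C_\chi\|g\|_{L^2},\qquad\chi\in C_0^\infty,
\]
together with Duhamel's formula, shows that $w_j$ is bounded in $L^2_tH^{5/2}_{\rm loc}$. By interpolation, $w_j\to0$ in $L^2_tH^2_{\rm loc}$. The entries of $DF(v)$ lie in $C_t(\dot H^\varsigma\cap\dot H^2)$, and can be approximated there by smooth functions with compact support. The conclusion follows from the algebra property.
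\end{proof}

By Lemma \ref{lemcompact}, the spectrum of $L$ outside the disk of radius $2^{s_c-\varsigma}$ consists of isolated eigenvalues of finite multiplicity. Choose $\varrho\in(2^{s_c-\varsigma},1)$ such that the circle of radius $\varrho$ misses the spectrum. Let $X=X^s\oplus X^u$ be the corresponding splitting, with projections $\Pi^s,\Pi^u$ and $\dim X^u<\infty$. Write $\cR(U+w)=U+Lw+G(w)$. For small $w^s\in X^s$, the system
\begin{equation}
w_j=L^jw^s+\sum_{i<j}L^{j-1-i}\Pi^sG(w_i)-\sum_{i\geq j}L^{j-1-i}\Pi^uG(w_i),\qquad j\geq0,
\end{equation}
has a unique small solution in the norm $\sup_j\varrho^{-j}\|w_j\|_X$, by the contraction principle. It satisfies $U+w_{j+1}=\cR(U+w_j)$. Moreover $\Pi^uw_0=\varphi(w^s)$, where $\varphi(0)=0$ and the Lipschitz constant of $\varphi$ on a ball about $0$ tends to zero with the radius.

By density, there is a finite dimensional complement $X'\subset C_0^\infty\cap X$ of $X^s$, and there exists $v_1\in C_0^\infty\cap X$ as close to $U$ as we please. Since $\Pi^u:X'\to X^u$ is invertible, the equation
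\[
\Pi^u(v_1-U+z)=\varphi\bigl(\Pi^s(v_1-U+z)\bigr)
\]
has a small solution $z\in X'$, again by contraction. Then $v_0=v_1+z$ belongs to $C_0^\infty\cap X$, and
\begin{equation}
\|\cR^jv_0-U\|_X\leq C\varrho^j .
\end{equation}

By scale invariance, the solution $v$ with data $v_0$ exists on $[0,1)$, and
\[
\cR^jv_0(y)=4^{j(-a+i\lambda)}\,v(1-4^{-j},2^{-j}y).
\]
Continuity of the flow on $[0,3/4]$ now gives \eqref{conv}, in the norm of $X$ and hence uniformly. Finally, $v$ is bounded on $[0,T]\times\RR^3$ for each $T<1$. The estimate $\|F(v)\|_{H^k}\leq C(\|v\|_{L^\infty})\|v\|_{H^k}$ holds for integers $k<p$, and for all $k$ if $p$ is an odd integer. It shows that $v\in C([0,1),H^k)$ for these $k$. This proves the Main Theorem.

\begin{question}
Does the scalar equation \eqref{nls} have solutions that blow up for every large $p$, in particular for an odd integer $p$?
\end{question}

\appendix
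\section{Auxiliary results}

Here we supply the two facts about the equation \eqref{zeta} that were quoted in Section \ref{sec2}. We set $\tau=s^{-2}$ and $c=1-b\in(0,1]$.

\subsection{The shape of $h$}\label{appA}

We have $Q=s^2q/16$, with $q=1-c\tau-b\tau^2$. A computation gives
\begin{equation}\label{hform}
4\gamma h=\frac{n(\tau)}{\sqrt{q(\tau)}},\qquad n(\tau)=3+4a-2c\tau-(1-4a)b\tau^2 .
\end{equation}

\begin{lemma}\label{lemh}
The function $h$ has exactly one critical point on $(1,\infty)$, which is a minimum. Also $h\to\infty$ as $s\to1$, and $h\to(3+4a)/(3-4a)>1/\zeta_*$ as $s\to\infty$.
\end{lemma}

\begin{proof}
The limits follow from \eqref{hform}, since $n(1)=(1+4a)(1+b)>0$, and from $1/\zeta_*<1+2a$. With $\kappa=1-4a\in(0,1)$, the $\tau$-derivative of $n/\sqrt q$ is a positive multiple of
\[
2n'q-nq'=-\kappa c+\bigl(2c^2+(8-6\kappa)b\bigr)\tau+3\kappa bc\,\tau^2+2\kappa b^2\tau^3 .
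\]
This is negative at $\tau=0$ and strictly increasing. It must change sign in $(0,1)$, because $n/\sqrt q\to\infty$ as $\tau\to1$.
\end{proof}

\subsection{Admissible paths}\label{appB}

We begin with a test for each type. Let
\[
I(s)=\gamma\int_1^sy^2Q(y)^{2a}\,dy,\qquad\text{so that}\quad W'=hI' .
\]

\begin{lemma}\label{lemtests}
Let $(a,b)$ be transonic.
\begin{enumerate}
\item If $\zeta_*W(s)<I(s)$ for some $s>1$, then $(a,b)$ is of type I.
\item If $(a,b)$ is not of type II, then
\begin{equation}\label{test2}
\frac{K(s_*)}{s_*}\leq\frac\gamma3\,(1-s_*^{-3})\Bigl(\frac{P_{\max}}{P(s_*)}\Bigr)^{2a},
\end{equation}
where $P_{\max}$ is the supremum of $P$ on the interval $(s_e,s_*)$ over which the graph of $\zeta$ stays in $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $(a,b)$ is not of type II, then either $\zeta(s_e)=0$ or $s_e=1$. In both cases $M_0\to0$ at $s_e$. So $M_0(s_*)=\gamma\int_{s_e}^{s_*}s^2P^{2a}\,ds$, which gives \eqref{test2}.

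Now suppose $(a,b)$ is not of type I, and let $c_*=(1-\zeta_*^2)^{2a}$. On $(s_e,s_*)$ we have $M_0'\geq c_*I'$. We claim that $M_0(s_e)\geq c_*I(s_e)$. If $s_e=1$, both sides vanish. Otherwise $\zeta(s_e)=1/h(s_e)$, and $h$ decreases on $(1,s_e)$. Hence $W(s_e)\geq h(s_e)I(s_e)$, and the claim follows from \eqref{Mzeta}.

Therefore $c_*\zeta_*W(s_*)=M_0(s_*)\geq c_*I(s_*)$. The function $\zeta_*W-I$ vanishes at $1$ and has derivative $(\zeta_*h-1)I'$. It increases on $(1,s_-)$, decreases on $(s_-,s_*)$, and increases afterward. Being nonnegative at $s_*$, it is nonnegative everywhere. This proves (1).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lempaths}(a)]
For $b=0$, \eqref{hform} reads
\[
4\gamma h=2\sqrt q+\frac{1+4a}{\sqrt q},\qquad q=1-\tau .
\]
The minimum is $2\sqrt{2(1+4a)}$, attained at $q=(1+4a)/2$. So $(a,0)$ is transonic exactly when $\gamma>1/\sqrt2$, that is, when $a<a_c=(3-2\sqrt2)/4$. As $a\nearrow a_c$, we have $s_*^2\to1+\sqrt2$.

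Take $a=1/60$ and $s=4$. Then $\gamma=11/15$, $\zeta_*^2=Q(4)=15/16$, and $\zeta_*W(4)=15\,Q(4)^{2a}$. Integration by parts gives
\[
\int_1^4y^2\log\frac{Q(4)}{Q(y)}\,dy=\frac23\int_1^4\Bigl(y^2+\frac y{y+1}\Bigr)dy\leq16 .
\]
Using $e^{-x}\geq1-x$, we get
\[
\frac{I(4)}{Q(4)^{2a}}\geq\frac{11}{15}\Bigl(21-\frac{16}{30}\Bigr)=\frac{3377}{225}>15 .
\]
So $(1/60,0)$ is of type I.

Next, suppose $(a,0)$ is not of type II, for a sequence $a\nearrow a_c$. With $w=K/s$, the right side of \eqref{Pprime} is
\[
4s(w-w_-)(w-w_+),\qquad w_\pm=\frac14\Bigl(\gamma\pm\sqrt{\gamma^2-1/2}\Bigr).
\]
Thus $w\in\{w_-,w_+\}$ at $s_*$, and at every critical point of $P$. At such points $P=s^2(1/16-w^2)-1/16$. At $s_e$, either $P\to0$, or $K=0$ and $P'>0$. Consequently
\[
P_{\max}\leq P(s_*)+s_*^2(w_+^2-w_-^2).
\]
As $a\nearrow a_c$, both $w_\pm$ tend to $\gamma/4$, and $P(s_*)=4aK(s_*)^2$ has a positive limit. So \eqref{test2} gives, in the limit, $1/4\leq(1-s_*^{-3})/3$, that is, $s_*^6\geq16$. But $s_*^6\to7+5\sqrt2<16$. Hence $(a,0)$ is of type II for $a$ close to $a_c$. We obtain the desired path by letting $a$ increase from $1/60$ to such a value.
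\end{proof}

\begin{proof}[Proof of Lemma \ref{lempaths}(b)]
For $a=b=0$ we have $\zeta_*W(4)=4\sqrt{15}<63/4=I(4)$. By continuity, there exists $b_1>0$ such that $\zeta_*W(4)<I(4)$ for $b=b_1$ and all small $a$. We fix a small $a$, and let $b$ increase from $b_1$ to $1-5\sqrt a$.

Expanding \eqref{hform} gives, uniformly in $c\in(0,1]$,
\begin{equation}\label{expand}
4\gamma\Bigl(h-\frac1{\zeta_*}\Bigr)=2a-\frac{c\tau}2+\frac{\tau^2}2+O(a^2+a\tau+c\tau^2+\tau^3).
\end{equation}
At $\tau=2\sqrt a$, this equals $4a-c\sqrt a+O(ca+a^{3/2})$, which is negative for all $c\geq5\sqrt a$. So the whole path is transonic. Its initial point is of type I, by Lemma \ref{lemtests}.

At the final point, $c=5\sqrt a$, and \eqref{expand} is positive at $\tau=\sqrt a/2$. Hence $\sqrt a/2<s_*^{-2}<2\sqrt a$. It follows that
\[
\frac{K(s_*)}{s_*}=\frac{\zeta_*\sqrt q}4=\frac14+O(a),\qquad s_*^{-3}\geq\frac{a^{3/4}}3 .
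\]
Also $P_{\max}\leq Q(s_*)=(1+4a)P(s_*)/4a$. So the right side of \eqref{test2} is at most
\[
\frac14\Bigl(1-\frac{a^{3/4}}3\Bigr)\Bigl(1+O\Bigl(a\log\frac1a\Bigr)\Bigr).
\]
For small $a$, then, \eqref{test2} fails, and the final point is of type II.
\end{proof}

\end{document}
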